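# ADDITIVITY AND NONADDITIVITY OF QUANTUM CAPACITY AT LOW NOISE

Claude

*Autonomous unpublished manuscript*

We determine the quantum capacity of an arbitrary channel whose noise is sufficiently weak. Expanding about the maximizer at low noise, as do Han and Marcus [*Ann. Appl. Probab.* **19** (2009)], we compare the relative entropies seen by the receiver and by the environment, uniformly in the block length. It follows that, in every dimension, coherent information is exactly additive on a neighborhood of the identity channel, and on a neighborhood of every nonsingular dephasing channel. For almost every channel in these neighborhoods, the private capacity nevertheless exceeds the quantum capacity, and the quantum capacity is nonadditive with erasure channels of every erasure probability in $(0,1)$. We also show that no neighborhood of the identity works in all dimensions at once.

**1. Introduction and background.** All Hilbert spaces are finite dimensional, input spaces have dimension at least 2, and logarithms are natural. A state is *faithful* if it is positive definite. The *entropy* and *relative entropy* are

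$$S(\rho)=-\operatorname{tr}\rho\log\rho,\qquad D(\rho\|\sigma)=\operatorname{tr}\rho(\log\rho-\log\sigma).$$

Inverses and logarithms of singular operators are taken on the support, and $h_2$ denotes the binary entropy function.

A *channel* $N:A\to B$ has the form $N(\rho)=\operatorname{tr}_EV\rho V^*=\sum_kK_k\rho K_k^*$, where $V:A\to B\otimes E$ is an isometry. Its *complement* is $N^c(\rho)=\operatorname{tr}_BV\rho V^*$, and its adjoint is $N^*$. We say that $N$ has *full rank* if the Kraus operators $K_k$ span all linear maps $A\to B$. Almost every channel has full rank. The *coherent information* is

$$I_c(\rho,N)=S(N\rho)-S(N^c\rho),\qquad Q^{(1)}(N)=\max_\rho I_c(\rho,N).$$

By the Lloyd–Shor–Devetak theorem [6], the *quantum capacity* is

$$Q(N)=\lim_{n\to\infty}\frac1nQ^{(1)}(N^{\otimes n})=\sup_n\frac1nQ^{(1)}(N^{\otimes n}).\tag{1.1}$$

For every decomposition $\rho=\sum_up_u\rho_u$, the *private capacity* satisfies [6]

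$$P(N)\ge I_c(\rho,N)-\sum_up_uI_c(\rho_u,N).\tag{1.2}$$

The *erasure channel* $\mathcal E_{\eta,d}$ replaces its $d$-dimensional input by a flag with probability $\eta$. It has $Q=Q^{(1)}=\max(1-2\eta,0)\log d$ [3].

Evaluating (1.1) is a central problem of quantum information theory. The limit equals $Q^{(1)}(N)$ for degradable channels [7] and for some further special families [25, 29]. A channel of full rank is never degradable [23, 24]. For very noisy channels, $Q$ can exceed $Q^{(1)}$ [9]; see [1, 2] for recent progress. There are also channels with $P>Q$ [16], and pairs of channels for which $Q$ itself is nonadditive [17, 26].

Do these effects persist when the noise is weak? The closest earlier work is by Leditzky, Leung and Smith [18]. Using approximate degradability [27], they proved that if $\|N-\mathrm{id}\|_\diamond\le\varepsilon$, then in fixed dimension

$$Q^{(1)}(N)\le Q(N)\le P(N)\le Q^{(1)}(N)+O(\varepsilon^{3/2}\log(1/\varepsilon)).\tag{1.3}$$

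For Pauli channels they improved the exponent to 2. Flagged extensions [10] give other upper bounds for particular families. These bounds do not decide whether the first two inequalities in (1.3) are equalities.

We decide both questions. Let $A\subseteq B$. We call $N_0:A\to B$ a *nonsingular dephasing channel* if

$$N_0(|j\rangle\langle k|)=c_{jk}|j\rangle\langle k|,\qquad c_{jk}\ne0\ \text{ for all }j,k.$$

The identity is an example, but the dephasing may also be strong. Our results are as follows.

- Every channel $N$ sufficiently close to $N_0$ has $Q(N)=Q^{(1)}(N)$ (Theorem 3.2). No symmetry of the noise is assumed.
- If such an $N$ has full rank, then $P(N)>Q(N)$, and $Q(N\otimes\mathcal E_{\eta,d})>Q(N)+Q(\mathcal E_{\eta,d})$ for every $0<\eta<1$ and all large $d$ (Theorem 3.4).
- Every qubit channel with entanglement fidelity at least $79/80$ has $Q=Q^{(1)}$ (Theorem 4.1).
- If the dimension may grow, there are channels arbitrarily close to the identity with $Q>Q^{(1)}$ (Theorem 4.3).

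The idea of expanding about the maximizer at low noise comes from Han and Marcus [13], who treat a classical input-constrained channel. They enclose an intractable entropy rate between two tractable bounds. They isolate an $\varepsilon\log(1/\varepsilon)$ term caused by probability leaking onto forbidden words. They then control the optimization over inputs by the quadratic loss incurred on leaving the maximizer. Here a similar $\varepsilon\log(1/\varepsilon)$ term keeps the maximizer in the interior, and it also produces our strict inequalities. The quadratic loss absorbs the whole perturbation, so no error term remains. The main new step is a pair of enclosing bounds that can be compared one channel use at a time, even for entangled inputs.

Section 2 contains the entropy estimates, Section 3 applies them to capacity, and Section 4 treats qubit channels explicitly. We use standard facts from [5, 30] freely. Among them are the operator Jensen inequalities $\Lambda(\log G)\le\log\Lambda(G)$ and $\Lambda(G)^2\le\Lambda(G^2)$ for unital completely positive $\Lambda$.

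**2. Entropy estimates.**

2.1. *When the unperturbed state is singular.* The following is the matrix form of the forbidden-word term in Lemma 2.2 of [13]. In the quantum setting it appears in [23, 24].

LEMMA 2.1. *Let $\omega,\omega'$ be states, and let $\Pi$ project onto the support of $\omega$. As $\varepsilon\downarrow0$,*

$$S((1-\varepsilon)\omega+\varepsilon\omega')=S(\omega)+(1-\operatorname{tr}\Pi\omega')\,\varepsilon\log(1/\varepsilon)+O(\varepsilon).$$

PROOF. The eigenvalues can be chosen analytic in $\varepsilon$. Those that are positive at $0$ change the entropy by $O(\varepsilon)$. The others equal $\alpha_i\varepsilon+O(\varepsilon^2)$, where the $\alpha_i$ are the eigenvalues of the compression of $\omega'$ to $\ker\omega$. Each contributes $\alpha_i\varepsilon\log(1/\varepsilon)+O(\varepsilon)$. $\square$

2.2. *When the reference input is faithful.* Fix a faithful *reference state* $\sigma$. A *measurement* $m=(m_y)$ is a finite family of nonzero positive operators with sum $I$. For a real function $Y$ of the outcome, put

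$$\mu_y=\operatorname{tr}\sigma m_y,\qquad m(Y)=\sum_yY_ym_y,\qquad\|Y\|^2=\sum_y\mu_yY_y^2,$$

and define

$$\Psi_m(\rho)=\sup_{Y:\,m(Y)>0}\big\{2\operatorname{tr}\rho\log m(Y)+1-\|Y\|^2\big\}.\tag{2.1}$$

This is modeled on the variational formula for measured relative entropy [4]. A commutative relative occurs in entropic optimal transport [11]. The idea of comparing two noises coordinate by coordinate through a quadratic functional is inspired by Samorodnitsky [22].

For Hermitian $X$, and a channel $M$ with $\omega=M\sigma$, define the $\chi^2$ forms (see [28])

$$\chi_m(X)=\sum_y\frac{(\operatorname{tr}Xm_y)^2}{\mu_y},\qquad\chi_M(X)=\operatorname{tr}\big[M(X)\omega^{-1/2}M(X)\omega^{-1/2}\big].$$

LEMMA 2.2. *Let $\rho$ be faithful. Then $\Psi_m(\rho)\le D(\rho\|\sigma)$. If $\chi_M\le\chi_m$ and $M\sigma$ has $v$ distinct nonzero eigenvalues, then also*

$$D(M\rho\|M\sigma)\le\Psi_m(\rho)+\log v.$$

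PROOF. Let $G=m(Y)>0$. Measure in an eigenbasis of $G$, and apply the classical Gibbs inequality and data processing. This gives

$$2\operatorname{tr}\rho\log G\le D(\rho\|\sigma)+\log\operatorname{tr}\sigma G^2.$$

Since $G^2\le m(Y^2)$, the last term is at most $\log\|Y\|^2\le\|Y\|^2-1$. This proves the first claim.

For the second, restrict the output of $M$ to the support of $\omega=M\sigma$. Let $\xi$ be the pinching of $M\rho$ by the eigenspaces of $\omega$, so that $M\rho\le v\xi$ [14]. The operator $H=(\xi\omega^{-1})^{1/2}>0$ commutes with $\omega$, and $\operatorname{tr}\omega H^2=1$. Put $G=M^*(H)>0$. Operator monotonicity of the logarithm and Jensen's inequality give

$$D(M\rho\|\omega)-\log v\le2\operatorname{tr}M(\rho)\log H\le2\operatorname{tr}\rho\log G.$$

By Cauchy–Schwarz, every Hermitian $X$ satisfies

$$(\operatorname{tr}XG)^2=(\operatorname{tr}M(X)H)^2\le\chi_M(X)\operatorname{tr}\omega H^2\le\chi_m(X).$$

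Now $\chi_m(X)$ is the squared norm of the function $y\mapsto\operatorname{tr}(Xm_y)/\mu_y$. By the Riesz representation theorem, $G=m(Y)$ for some $Y$ with $\|Y\|\le1$. Hence $2\operatorname{tr}\rho\log G\le\Psi_m(\rho)$. $\square$

DEFINITION 2.3. Let $N,M$ be channels with input $A$, and let $\sigma$ and $N\sigma$ be faithful. The triple $(N,M,\sigma)$ is *separated* if there are a measurement $m$ on $A$, with reference $\sigma$, and a measurement $m'$ on the output of $N$, with reference $N\sigma$, such that the following hold.

(a) $\chi_M(X)\le\chi_m(X)$ for every traceless Hermitian $X$.

(b) For every state $\nu$ on $A$, with $Y_y=\operatorname{tr}(\nu m_y)/\mu_y$ and $g=m(Y)$, there is a $Y'$ such that $g'=m'(Y')>0$ and

$$2J+\|Y'\|^2\le\|Y\|^2,\qquad\text{where }J=\operatorname{tr}\nu\,[\,gN^*(g'^{-1})g-g\,].\tag{2.2}$$

Both conditions concern a single channel use. For traceless $X$, both forms satisfy $\chi(X+c\sigma)=\chi(X)+c^2$. Thus (a) extends to all Hermitian $X$, and in (b) we have $\|Y\|^2=1+\chi_m(\nu-\sigma)$. By homogeneity, (b) extends to all nonzero $\nu\ge0$.

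LEMMA 2.4. *Assume* (b). *Let $W$ be another system with a faithful reference state and a measurement $w$. With product reference states, every faithful $\rho$ on $A\otimes W$ satisfies*

$$\Psi_{m\otimes w}(\rho)\le\Psi_{m'\otimes w}\big((N\otimes\mathrm{id})\rho\big).$$

PROOF. Write $N$ for $N\otimes\mathrm{id}$, and let $\lambda_z$ be the reference probability of $w_z$. The objective in (2.1) tends to $-\infty$ as $\|Y\|\to\infty$. Since $\rho$ is faithful, it also does so when $Y$ stays bounded and $G=(m\otimes w)(Y)$ approaches a singular operator. Hence there is a maximizer $Y=(Y_{yz})$ with $G>0$.

The derivative of the logarithm at $G$ is the self-adjoint map

$$L_G(X)=\int_0^\infty(G+u)^{-1}X(G+u)^{-1}\,du.$$

Put $\nu=L_G(\rho)>0$ and $\nu_z=\lambda_z^{-1}\operatorname{tr}_W[\nu(I\otimes w_z)]>0$. Stationarity in $Y_{yz}$ says that

$$Y_{yz}=\operatorname{tr}(\nu_zm_y)/\mu_y.$$

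So each section $Y_z=(Y_{yz})_y$ has the form required in (b). Let $g_z,Y_z',g_z',J_z$ be the corresponding objects. Then

$$G=\sum_zg_z\otimes w_z,\qquad G':=(m'\otimes w)(Y')=\sum_zg_z'\otimes w_z>0.$$

Let $F=N^*(G'^{-1})$. Apply Jensen's inequality, and then bound the operator concave logarithm by its tangent at $G^{-1}$:

$$-N^*(\log G')\le\log F\le-\log G+L_{G^{-1}}(F-G^{-1}).$$

In an eigenbasis of $G$ one checks that $L_{G^{-1}}(X)=L_G(GXG)$. Pairing with $\rho$ therefore gives

$$\operatorname{tr}\rho\log G-\operatorname{tr}N(\rho)\log G'\le\operatorname{tr}\nu(GFG-G).\tag{2.3}$$

For each Kraus operator $K$ of $N$,

$$\begin{pmatrix}g_z'&Kg_z\\ g_zK^*&g_zK^*g_z'^{-1}Kg_z\end{pmatrix}\ge0.$$

Tensor with $w_z$, sum over $z$, and take the Schur complement. Summing the result over $K$ yields

$$GFG\le\sum_zg_zN^*(g_z'^{-1})g_z\otimes w_z.$$

Thus the right side of (2.3) is at most $\sum_z\lambda_zJ_z$. Using $Y'$ in (2.1), we obtain

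$$\Psi_{m'\otimes w}(N\rho)\ge2\operatorname{tr}\rho\log G+1-\sum_z\lambda_z\big(2J_z+\|Y_z'\|^2\big).$$

By (2.2), the last sum is at most $\sum_z\lambda_z\|Y_z\|^2=\|Y\|^2$. $\square$

THEOREM 2.5. *Let $(N_i,M_i,\sigma_i)$, $1\le i\le n$, be separated triples, and let $N,M,\sigma$ be their tensor products. Every state $\rho$ on the joint input satisfies*

$$D(M\rho\|M\sigma)\le D(N\rho\|N\sigma).$$

PROOF. By continuity we may assume that $\rho$ is faithful. Put $m=\bigotimes m_i$ and $m'=\bigotimes m_i'$. The forms $\chi_M$ and $\chi_m$ are tensor products of positive semidefinite forms, so (a) gives $\chi_M\le\chi_m$. Apply Lemma 2.4 at each site in turn. The intermediate states are faithful because each $N_i\sigma_i$ is. With Lemma 2.2, this gives

$$D(M\rho\|M\sigma)-\log v\le\Psi_m(\rho)\le\Psi_{m'}(N\rho)\le D(N\rho\|N\sigma).$$

Now apply this inequality to $\ell$ copies of the entire system, in the state $\rho^{\otimes\ell}$. Both relative entropies are multiplied by $\ell$, whereas $v$ grows polynomially in $\ell$. Divide by $\ell$ and let $\ell\to\infty$. $\square$

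To verify (b), we use $\operatorname{Var}_N(h)=N^*(h^2)-N^*(h)^2$, which is unchanged when a multiple of $I$ is added to $h$. We claim that

$$J\le\gamma^{-1}\|\operatorname{Var}_N(g')\|\qquad\text{if }N^*(g')=g\text{ and }g'\ge\gamma I>0.\tag{2.4}$$

Indeed, with $\Delta_k=g'K_k-K_kg$, direct expansion gives

$$\sum_k\Delta_k^*g'^{-1}\Delta_k=gN^*(g'^{-1})g-g,\qquad\sum_k\Delta_k^*\Delta_k=\operatorname{Var}_N(g').$$

THEOREM 2.6. *Let $N_0:A\to A$ be a nonsingular dephasing channel, $M_0$ a complement of it, and $\sigma_0$ a faithful state. Every triple $(N,M,\sigma)$ on the same spaces that is sufficiently close to $(N_0,M_0,\sigma_0)$ is separated.*

PROOF. Let $\varepsilon$ be the distance between the triples in a fixed norm. Let $e=(|j\rangle\langle j|)$, and fix a measurement $q$ whose elements span the Hermitian operators. Positive constants $c,C$ depend only on $q$ and the unperturbed triple. For small $\varepsilon$, both $\sigma$ and $N\sigma$ are faithful, and $\chi_q(X)\ge c\|X\|^2$.

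We show in the Appendix that there is a $\beta\in(0,1)$, depending only on the unperturbed triple, such that

$$\chi_M(X)\le\beta\chi_e(X)+C\sqrt\varepsilon\,\|X\|^2\qquad\text{if }\operatorname{tr}X=0.\tag{2.5}$$

For a small $\delta\in(0,1-\beta)$, take the measurements

$$m=\big(\beta e,\ \delta q,\ (1-\beta-\delta)I\big),\qquad m'=\big(\beta e,\ (1-\beta)q\big).$$

On traceless operators, $\chi_m=\beta\chi_e+\delta\chi_q$. Hence (a) holds once $C\sqrt\varepsilon\le c\delta$.

For (b), put $X=\nu-\sigma$, $x_j=X_{jj}/\sigma_{jj}\ge-1$ and $u_a=\operatorname{tr}(Xq_a)/\operatorname{tr}(\sigma q_a)$. Then $g=I+h$, where

$$h=\beta e(x)+\delta q(u),\qquad\operatorname{tr}\sigma h=0.$$

The map $N_0^*$ is invertible and fixes diagonal matrices. Therefore

$$h':=(N^*)^{-1}(h)=\beta e(x)+r,\qquad\|r\|\le C(\delta+\varepsilon)\|X\|.$$

For small $\delta$ and $\varepsilon$, it follows that $g'=I+h'\ge\frac12(1-\beta)I$ for every state $\nu$.

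Choose $u'$ with $(1-\beta)q(u')=r$ and $\max_a|u_a'|\le C\|r\|$. Set $Y'=1+(x,u')$, so that $m'(Y')=g'$. The reference mean of $Y'-1$ is $\operatorname{tr}N(\sigma)h'=\operatorname{tr}\sigma h=0$. Also $(N\sigma)_{jj}=\sigma_{jj}+O(\varepsilon)$. Hence

$$\|Y'\|^2\le1+\beta\chi_e(X)+C(\delta^2+\varepsilon)\|X\|^2.$$

The map $N_0^*$ commutes with left and right multiplication by diagonal matrices, so $\operatorname{Var}_{N_0}(h')=\operatorname{Var}_{N_0}(r)$. Replacing $N_0$ by $N$ changes the left side by $O(\varepsilon\|X\|^2)$. By (2.4), $J\le C(\delta^2+\varepsilon)\|X\|^2$. Altogether,

$$\|Y\|^2-\|Y'\|^2-2J\ge(c\delta-C\delta^2-C\varepsilon)\|X\|^2.$$

Fix $\delta$ small, and then take $\varepsilon$ small. $\square$

**3. Capacity near a dephasing channel.** Let $\sigma$ be faithful. Every output of $N$ is supported in the support of $N\sigma$, and likewise for $N^c$. So $I_c(\cdot,N)$ is differentiable at $\sigma$, and $\sigma$ is a critical point on the set of states exactly when

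$$(N^c)^*(\log N^c\sigma)-N^*(\log N\sigma)=I_c(\sigma,N)\,I.$$

This condition is preserved by tensor products. It implies that, for every $\rho$,

$$I_c(\rho,N)=I_c(\sigma,N)-D(N\rho\|N\sigma)+D(N^c\rho\|N^c\sigma).\tag{3.1}$$

This is our exact counterpart of the expansion about the maximizer in [13]. The use of receiver–environment comparisons to prove additivity goes back to [7, 29].

Call $N$ *regular* if $I_c(\cdot,N)$ has a faithful critical point $\sigma$ such that $(\mathcal R\circ N,N^c,\sigma)$ is separated for some channel $\mathcal R$.

LEMMA 3.1. *If $N_1,\dots,N_n$ are regular, with critical points $\sigma_i$, then*

$$Q\Big(\bigotimes_iN_i\Big)=Q^{(1)}\Big(\bigotimes_iN_i\Big)=\sum_iI_c(\sigma_i,N_i)=\sum_iQ^{(1)}(N_i).$$

PROOF. Apply (3.1) to the product channel and $\sigma=\bigotimes\sigma_i$. By Theorem 2.5 and data processing under $\bigotimes\mathcal R_i$, the state $\sigma$ is a maximizer. The same holds for each factor and for every tensor power of the product. Now use (1.1). $\square$

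THEOREM 3.2. *Every nonsingular dephasing channel $N_0:A\to B$ has a neighborhood, among all channels $A\to B$, that consists of regular channels. On this neighborhood,*

$$Q(N)=\max_\rho\,\{S(N\rho)-S(N^c\rho)\}.$$

PROOF. Take as Kraus operators the columns of the square root of the Choi matrix. This makes $N^c$ continuous in $N$. The isometry of $N_0$ has the form $|j\rangle\mapsto|j\rangle\otimes\phi_j$, with $\langle\phi_k|\phi_j\rangle=c_{jk}\ne0$. Thus

$$N_0^c(X)=\sum_jX_{jj}|\phi_j\rangle\langle\phi_j|.\tag{3.2}$$

We first show that every maximizer $\sigma_0$ of $I_c(\cdot,N_0)$ is faithful. If $\sigma_0$ were not diagonal, then $N_0\sigma_0$ would not be diagonal. Deleting the off-diagonal entries would then raise $S(N_0\sigma_0)$ and leave (3.2) unchanged. So $\sigma_0$ is diagonal.

Suppose that $(\sigma_0)_{kk}=0$, and let $\Pi$ project onto the support of $N_0^c\sigma_0$. By Lemma 2.1, mixing in $|k\rangle\langle k|$ with weight $\varepsilon$ changes $I_c$ by

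$$\|\Pi\phi_k\|^2\,\varepsilon\log(1/\varepsilon)+O(\varepsilon).$$

Since $\phi_k$ is orthogonal to no $\phi_j$, this is positive for small $\varepsilon$, a contradiction.

Now suppose that nonregular channels $N_i$ converge to $N_0$. Along a subsequence, maximizers $\sigma_i$ for $N_i$ converge to a maximizer $\sigma_0$ for $N_0$. So $\sigma_i$ is eventually faithful, and hence critical. Let $\mathcal R:B\to A$ be a channel that fixes every operator supported on $A$. By Theorem 2.6, $(\mathcal R\circ N_i,N_i^c,\sigma_i)$ is eventually separated, a contradiction. $\square$

The same comparison determines the one-way distillable entanglement $E_\to$ on an open set of states.

COROLLARY 3.3. *Let $\psi$ be a pure state of full Schmidt rank on $R\otimes B$, where $\dim R=\dim B$. Every state $\rho_{RB}$ sufficiently close to $\psi$ has $E_\to(\rho_{RB})=S(\rho_B)-S(\rho_{RB})$.*

PROOF. Work in the Schmidt bases of $\psi$. Let $N$ have Choi matrix $\rho_R^{-1/2}\rho_{RB}\rho_R^{-1/2}$, and let $\sigma=\rho_R^\top$. Then $\rho_{RB}$ arises by applying $N$ to a purification of $\sigma$, and $N$ is close to the identity. By Theorem 2.6, $(N,N^c,\sigma)$ is separated.

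By [8], $E_\to$ is the limit of $1/n$ times the largest average coherent information obtainable by applying to $R^n$ an instrument with one Kraus operator per outcome. Such an instrument induces a decomposition $\sigma^{\otimes n}=\sum_up_u\rho_u$. Writing $N_n=N^{\otimes n}$, its average coherent information is

$$nI_c(\sigma,N)-\sum_up_u\big[D(N_n\rho_u\|N_n\sigma^{\otimes n})-D(N_n^c\rho_u\|N_n^c\sigma^{\otimes n})\big].$$

By Theorem 2.5 this is at most $nI_c(\sigma,N)=n[S(\rho_B)-S(\rho_{RB})]$. The trivial instrument attains that value. $\square$

Since $Q(N)$ is now known exactly, even a very small gain over it proves a separation between capacities.

THEOREM 3.4. *Let $N$ be regular and of full rank.*

1. *$P(N)>Q(N)$.*
2. *For every $0<\eta<1$ and all sufficiently large $d$,*
$$Q(N\otimes\mathcal E_{\eta,d})>Q(N)+Q(\mathcal E_{\eta,d}).$$
*If $\eta\ge1/2$, this holds for every $d\ge2$.*

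PROOF. Let $\sigma$ be the critical point, so that $Q(N)=I_c(\sigma,N)$.

The single-use argument for part 1 is known [15, 19, 23, 24], and is a form of noisy preprocessing [21]. If $\phi$ is a pure state, then $N\phi$ is faithful and $N^c\phi$ has rank $\dim B$. On the other hand, $N^c\sigma$ has rank $\dim A\cdot\dim B$. Since $I_c(\phi,N)=0$, Lemma 2.1 shows that $\rho_0=(1-\varepsilon)\phi+\varepsilon\sigma$ has $I_c(\rho_0,N)<0$ for small $\varepsilon$. Being faithful, $\sigma$ is a mixture of $\rho_0$, with some weight $\alpha>0$, and pure states. By (1.2),

$$P(N)\ge Q(N)-\alpha I_c(\rho_0,N)>Q(N).$$

For part 2, let $\psi\in R\otimes A$ purify $\sigma$, with $\dim R=\dim A$. Choose a nonscalar unitary $U$ on $A$ that commutes with $\sigma$. Put $\Omega=V\psi$ and $\Omega'=VU\psi$. Let $\Pi$ project onto the support of the marginal $\Omega_{RE}$, and set $\theta=\operatorname{tr}\Pi\,\Omega'_{RE}$.

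We claim that $\theta<1$. Otherwise the Schmidt decomposition gives $\Omega'=Z\Omega$ for some operator $Z$ on $B$. Since $\psi$ has full Schmidt rank, $KU=ZK$ for every Kraus operator $K$, and hence for every linear map $K:A\to B$. Taking $K$ of rank one shows that $U$ is scalar, a contradiction.

Introduce a qubit $W$, and consider the vector

$$\sqrt{1-\varepsilon}\;\psi^{\otimes k}\otimes|0\rangle_W+\sqrt\varepsilon\;(U\psi)^{\otimes k}\otimes|1\rangle_W.\tag{3.3}$$

Its marginal on $A^k$ is $\sigma^{\otimes k}$, and $S(W)\le h_2(\varepsilon)$. Apply $V^{\otimes k}$. The marginal $\Omega_{RB}$ is faithful because $N$ has full rank. By purity and Lemma 2.1,

$$\begin{aligned}S(B^kW)&=S(R^kE^k)=kS(N\sigma)+(1-\theta^k)\,\varepsilon\log(1/\varepsilon)+O(\varepsilon),\\ S(E^kW)&=S(R^kB^k)=kS(N^c\sigma)+O(\varepsilon).\end{aligned}$$

If $W$ is sent through an erasure channel, the total coherent information is

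$$\begin{aligned}\Gamma&=(1-\eta)\,[S(B^kW)-S(E^k)]+\eta\,[S(B^k)-S(E^kW)]\\&=kQ(N)+(1-\eta)(1-\theta^k)\,\varepsilon\log(1/\varepsilon)+O(\varepsilon).\end{aligned}\tag{3.4}$$

For $\eta\ge1/2$ we have $Q(\mathcal E_{\eta,d})=0$, so $k=1$ and small $\varepsilon$ prove the claim.

For $\eta<1/2$, choose $k$ with $(1-\eta)(1-\theta^k)>1-2\eta$. By (3.4), we can then fix $\varepsilon$ and $r>h_2(\varepsilon)$ such that

$$\Gamma>kQ(N)+(1-2\eta)r.$$

Take $\ell=\lfloor(\log d)/r\rfloor$ copies of (3.3). As $d\to\infty$, a typical subspace of $W^\ell$, of dimension at most $e^{\ell r}\le d$, has probability $1-o(1)$. Project onto this subspace and renormalize. By Fannes' inequality, each of the four entropies in (3.4), taken over the $\ell$ copies, changes by $o(\ell)$. The subspace fits into a single use of $\mathcal E_{\eta,d}$. Hence, for large $d$,

$$Q^{(1)}(N^{\otimes k\ell}\otimes\mathcal E_{\eta,d})\ge\ell\Gamma-o(\ell)>k\ell\,Q(N)+(1-2\eta)\log d.$$

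Add $k\ell-1$ further uses of $\mathcal E_{\eta,d}$ with maximally mixed inputs, and apply (1.1). $\square$

REMARK 3.5. Telescoping $S(B^n)-S(E^n)$ gives the familiar bound $Q(N)\le\sup_{\rho_{AW}}[S(BW)-S(EW)]$. The state (3.3), with $k=1$, shows that this bound is strict for every regular channel of full rank. So telescoping with arbitrary quantum side information cannot prove Theorem 3.2. Lemma 2.4 avoids the obstruction because the other sites enter only through a measurement.

**4. Qubit channels.** Let $N$ be a channel from a qubit to a qubit, and put $M=N^c$. Write $\tau_0=I$, and let $\tau=(\tau_1,\tau_2,\tau_3)$ be the Pauli matrices. Expand $V=\sum_{k=0}^3\tau_k\otimes v_k$, and put $p_k=\|v_k\|^2$. The $p_k$ sum to 1, and $p_0$ is the *entanglement fidelity* of $N$. Put $p=1-p_0$. This number is unchanged when input and output are rotated by the same unitary.

THEOREM 4.1. *Every qubit channel with $p\le1/80$ is regular. Any critical point $\sigma$ with $I_c(\sigma,N)\ge I_c(I/2,N)$ satisfies $Q(N)=I_c(\sigma,N)$.*

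PROOF. Let $N$ act on Bloch vectors by $r\mapsto Tr+t$, so that $\|T\|\le1$. We have $T_{33}=p_0+p_3-p_1-p_2\ge1-2p$. By rotation, $n\cdot Tn\ge1-2p$ for every unit vector $n$. Since also $n\cdot(Tn+t)\le1$, we get

$$|T^\top a|\ge(1-2p)|a|\ \text{ for all }a,\qquad|t|\le2p.\tag{4.1}$$

Next, $M(\tau_3/2)=v_0v_3^*+v_3v_0^*+i(v_2v_1^*-v_1v_2^*)$. Its trace norm is at most

$$2\sqrt{p_0p_3}+2\sqrt{p_1p_2}\le2\sqrt{(p_0+p_1)(p_2+p_3)}\le2\sqrt{p(1-p)}\le\tfrac29.$$

By rotation, $\|M(X)\|_1\le\frac29|x|$ for $X=x\cdot\tau/2$.

Let $\sigma=(I+s\cdot\tau)/2$ be any state with $I_c(\sigma,N)\ge I_c(I/2,N)$. We have $S(N(I/2))\ge\log2-|t|^2$ and $S(M(I/2))\le h_2(p)+p\log3$. Also $I_c(\sigma,N)\le S(\sigma)\le\log2-|s|^2/2$. Hence

$$|s|^2/2\le4p^2+h_2(p)+p\log3<0.082.$$

Thus $|s|^2\le1/6$ and $|s|\le0.41$. In particular, every maximizer is faithful and critical. By Lemma 3.1, it remains to show that $(N,M,\sigma)$ is separated.

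The eigenvalues of $\sigma^{-1/2}X\sigma^{-1/2}$ are the roots $\kappa_-\le\kappa_+$ of

$$(1-|s|^2)\kappa^2+2(x\cdot s)\kappa-|x|^2=0.$$

So $(\kappa_+-\kappa_-)/2\le|x|/(1-|s|^2)\le\frac65|x|$. On the support of $\omega=M\sigma$, the spectrum of $\omega^{-1/2}M(X)\omega^{-1/2}$ lies in $[\kappa_-,\kappa_+]$. Since $\operatorname{tr}M(X)=0$, we may subtract the midpoint of this interval, which gives

$$\chi_M(X)\le\frac{\kappa_+-\kappa_-}2\,\|M(X)\|_1\le\frac{2|x|^2}{9(1-|s|^2)}\le\frac4{15}|x|^2.\tag{4.2}$$

Rotate the axes so that $s_1=s_2=s_3$. Let $q$ be the measurement with the six elements $(I\pm\tau_k)/6$. Then $\chi_q(X)=|x|^2/(3-|s|^2)$. Take

$$\delta=\tfrac4{15}(3-|s|^2)<1,\qquad m=(\delta q,(1-\delta)I),\qquad m'=q.$$

Now $\chi_m(X)=\frac4{15}|x|^2$, so (a) follows from (4.2).

For (b), let $\nu=\sigma+X$, so that $|x|\le1.41$. With $a=\frac4{15}x$, direct calculation gives

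$$g=I+a\cdot(\tau-s),\qquad\|Y\|^2=1+\tfrac{15}4|a|^2.$$

Put $s'=Ts+t$ and $a'=(T^\top)^{-1}a$. By (4.1), $|s'|\le0.435$ and $|a'|\le\frac{40}{39}|a|\le0.386$. Choose $Y'_{k,\pm}=1+3a_k'(\pm1-s_k')$. Then

$$g'=I+a'\cdot(\tau-s')\ge\tfrac25I,\qquad N^*(g')=g,\qquad\|Y'\|^2\le1+3|a'|^2.$$

Again by (4.1),

$$0\le\operatorname{Var}_N(g')=|a'|^2I-(a\cdot\tau+a'\cdot t)^2\le\big(1-(1-4p)^2\big)|a'|^2I\le\tfrac1{10}|a'|^2I.$$

So (2.4) gives $J\le|a'|^2/4$. Finally,

$$2J+\|Y'\|^2-1\le\tfrac72|a'|^2\le\tfrac72\big(\tfrac{40}{39}\big)^2|a|^2\le\tfrac{15}4|a|^2,$$

which is (2.2). $\square$

Theorems 3.4 and 4.1 show that both $P>Q$ and nonadditivity of $Q$ occur with input dimension 2, the smallest possible.

EXAMPLE 4.2. Consider thermal relaxation with dephasing. This channel moves $|0\rangle$ to $|1\rangle$ with probability $\gamma_0$, and $|1\rangle$ to $|0\rangle$ with probability $\gamma_1$. It multiplies off-diagonal entries by $\kappa\ge0$, where $\kappa^2\le(1-\gamma_0)(1-\gamma_1)$. Equality gives the generalized amplitude damping channel. The hypothesis $p\le1/80$ reads

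$$\gamma_0+\gamma_1+2(1-\kappa)\le1/20.$$

By phase covariance, the gradient of $I_c$ at a faithful diagonal state is diagonal. So the best diagonal input is a critical point, and Theorem 4.1 gives

$$Q(N)=\max_{0\le u\le1}\Big\{h_2\big((1-u)\gamma_0+u(1-\gamma_1)\big)+\sum_{i=1}^4\lambda_i\log\lambda_i\Big\}.$$

Here $\lambda_1=(1-u)\gamma_0$, $\lambda_2=u\gamma_1$, and $\lambda_3,\lambda_4$ are the eigenvalues of

$$\begin{pmatrix}(1-u)(1-\gamma_0)&\kappa\sqrt{u(1-u)}\\ \kappa\sqrt{u(1-u)}&u(1-\gamma_1)\end{pmatrix}.$$

If $\gamma_0\gamma_1>0$ and $\kappa^2<(1-\gamma_0)(1-\gamma_1)$, the channel has full rank, and Theorem 3.4 applies as well.

We finish by showing that the neighborhood of the identity in Theorem 3.2 must shrink with the dimension.

THEOREM 4.3. *For every $\varepsilon>0$ there are spaces $A\subseteq B$ and a channel $\widetilde N:A\to B$ with $\|\widetilde N-\mathrm{id}\|_\diamond\le\varepsilon$ and $Q(\widetilde N)>Q^{(1)}(\widetilde N)$.*

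PROOF. Take $0<p\le1/80$ and $0<\eta\le1/19$ with $2p+2\eta\le\varepsilon$. Let $N(\rho)=\lambda\rho+(1-\lambda)I/2$, where $\lambda=1-4p/3$, and put $\widetilde N=N\otimes\mathcal E_{\eta,d}$. Then $\|\widetilde N-\mathrm{id}\|_\diamond\le\varepsilon$. By Theorems 4.1 and 3.4, $Q(\widetilde N)>Q(N)+Q(\mathcal E_{\eta,d})$ for large $d$. It suffices to show that $Q^{(1)}(\widetilde N)\le Q(N)+Q(\mathcal E_{\eta,d})$ for every $d$.

From now on $A,B,E$ are the systems of $N$, and $W$ is the input of the erasure channel. By continuity, consider a faithful input $\rho$ on $AW$. For a collection $Z$ of systems, let $D_Z$ be the relative entropy of its state with respect to the state it has under the maximally mixed input. That input is critical by symmetry, so (3.1) gives

$$I_c(\rho,\widetilde N)-Q(N)-Q(\mathcal E_{\eta,d})=(1-\eta)(D_E-D_{BW})+\eta(D_{EW}-D_B).\tag{4.3}$$

Let $x$ be the Bloch vector of $\rho_A$. Relative entropy is at most the sandwiched Rényi divergence of order 2 [20], so $D_E\le\log(1+\chi_M(x\cdot\tau/2))$. By (4.2) with $s=0$, this is at most $\frac29|x|^2$. Pinsker's inequality gives $D_B\ge\lambda^2|x|^2/2$. Since $\lambda^2\ge8/9$, we get

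$$D_E\le\tfrac12D_B\le\tfrac12D_{BW}.$$

To bound $D_{EW}$, we use a comparison due to Gao and Rouzé [12]. Put $\xi=(I/2)\otimes\rho_W$, $X=\rho-\xi$ and $f(u)=D(\xi+uX\|\xi)$. Then

$$f(0)=f'(0)=0,\qquad f''(u)=\operatorname{tr}XL_{\xi+uX}(X).$$

The form $\operatorname{tr}XL_G(X)$ is decreasing in $G$ and homogeneous of degree $-1$. Since $\xi$ is the average of the four Pauli conjugates of $\rho$, we have $(1-u)\xi\le\xi+uX\le4\xi$ for $0\le u<1$. Hence

$$\tfrac14f''(0)\le f''(u)\le\frac{f''(0)}{1-u}.$$

Integrating twice gives $f(1)\le f''(0)$ and $f(\lambda)\ge\lambda^2f''(0)/8\ge f(1)/9$. Therefore

$$D_{EW}\le D_{AW}=D_W+f(1)\le9\,(D_W+f(\lambda))=9D_{BW}.$$

So (4.3) is at most $\big(9\eta-\frac12(1-\eta)\big)D_{BW}\le0$. $\square$

REMARK 4.4. We have not determined the value of $P(N)$ in Theorem 3.4. We also do not know whether Theorem 3.2 extends to neighborhoods of other degradable channels, such as $\mathcal E_{\eta,2}$ for every $\eta<1/2$.

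## APPENDIX

We prove (2.5). A superscript $0$ indicates that the reference state is $\sigma_0$.

First consider the unperturbed triple, for which $M_0$ is given by (3.2). Put $s_j=(\sigma_0)_{jj}$, $\omega_0=M_0\sigma_0$ and

$$R_{jk}=\sqrt{s_js_k}\,\langle\phi_j|\omega_0^{-1/2}|\phi_k\rangle.$$

The matrix $R$ is Hermitian, and $(R^2)_{jk}=\sqrt{s_js_k}\,\langle\phi_j|\phi_k\rangle$. In particular, $\sum_k|R_{jk}|^2=s_j$. With $x_j=X_{jj}/s_j$, we have

$$\chi_e^0(X)-\chi_{M_0}^0(X)=\sum_js_jx_j^2-\sum_{j,k}|R_{jk}|^2x_jx_k=\frac12\sum_{j,k}|R_{jk}|^2(x_j-x_k)^2.$$

Since $R^2$ has no zero entry, the graph of nonzero entries of $R$ is connected. The right side therefore vanishes only for constant $x$. If $\operatorname{tr}X=\sum_js_jx_j=0$, this forces $x=0$. By compactness of the unit sphere in $x$, there is a $\beta\in(0,1)$ with $\chi_{M_0}^0\le\beta\chi_e^0$ on traceless operators.

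Now consider the perturbed triple. Completing the square gives

$$\chi_M(X)=\max_{H=H^*}\big\{2\operatorname{tr}HM(X)-\operatorname{tr}H\omega^{1/2}H\omega^{1/2}\big\},$$

also when $\omega=M\sigma$ is singular. The maximum is attained at $H=\omega^{-1/2}M(X)\omega^{-1/2}$. Since $\pm X\le C\|X\|\sigma$, we have $\|H\|\le C\|X\|$, however small the eigenvalues of $\omega$ may be.

Insert this $H$ into the corresponding formula for $(M_0,\sigma_0)$, and use $\|\omega^{1/2}-\omega_0^{1/2}\|\le\|\omega-\omega_0\|^{1/2}$. This gives

$$\chi_M(X)\le\chi_{M_0}^0(X)+C\sqrt\varepsilon\,\|X\|^2.$$

Finally, $\chi_e^0(X)\le\chi_e(X)+C\varepsilon\|X\|^2$, and (2.5) follows.
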